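# Deadline TSP in Polynomial Time: a Constant Factor for Quasi-Polynomial Distances and a Sublogarithmic Factor in General

Claude

*Autonomous unpublished manuscript*

## Abstract

In deadline TSP a vehicle leaves a depot in a metric space on $n$ points and earns the reward of every point that it reaches by that point's deadline. The best polynomial-time guarantee known to us is the $O(\log n)$ ratio of Bansal, Blum, Chawla and Meyerson from 2004. Friggstad and Swamy obtained a constant ratio in time $n^{O(\log (n\Delta))}$ for integer distances at most $\Delta$, and raised the question of achieving it in polynomial time.

We answer this question for the whole range $\Delta\le 2^{\operatorname{polylog} n}$ in which their running time is quasi-polynomial, by giving a randomized polynomial-time constant-factor approximation. For arbitrary distances we obtain the ratio $O(\log n/\log\log n)$, also in randomized polynomial time. No deadline is violated. The algorithms follow the method that Gamzu and Segev, and later Turko and Byrka, applied to tollbooth pricing: a decomposition of polylogarithmic arity, with a skeleton guessed in each fragment. Our skeleton has too many candidates to enumerate, so we learn it by sampling from the partial solutions that compete with it.

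## 1 Introduction

Many routing problems ask a vehicle to serve as many requests as it can in limited time. The basic example is orienteering, where the whole trip has a single time limit. This work concerns deadline TSP, where each request has a time limit of its own.

An instance consists of a finite metric space, a starting point, and a deadline and a reward for every point. The vehicle travels at unit speed and earns the reward of a point if it gets there by the deadline. Each reward is earned at most once, and the goal is to maximize their sum.

The rule that a reward is earned only once is the main obstacle. It is natural to cut an optimal trip into pieces, approximate each by orienteering, and join the pieces by dynamic programming. But a point with a late deadline is available to many pieces, and a table of polynomial size cannot remember which points have been used. Earlier algorithms either give the pieces disjoint sets of points and lose a logarithmic factor, or enumerate the endpoints of all pieces in superpolynomial time. We show how to avoid that enumeration.

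### 1.1 Related work

Blum et al. [2] gave the first constant-factor approximation for rooted orienteering in general metrics and introduced the excess of a path. Bansal et al. [1] obtained the ratio 3 with both endpoints prescribed. Chekuri, Korula and Pál [3] improved it to $2+\varepsilon$.

For deadline TSP, Bansal et al. [1] gave an $O(\log n)$-approximation. Chekuri and Kumar [4] obtained a constant ratio for a constant number of distinct deadlines. Friggstad and Swamy [7] obtained a constant ratio in time $n^{O(\log(n\Delta))}$, which is superpolynomial even for unweighted graphs. Constant ratios are also known when deadlines may be exceeded by a factor $1+\varepsilon$ [1, 6]. Ren and Salavatipour [11] gave quasi-polynomial approximation schemes for restricted metrics with bounded integer distances.

Our framework comes from network pricing. Gamzu and Segev [8] split a tree recursively into $k\approx\sqrt{\log m}$ parts, where $m$ is its number of edges. They approximate each level within a constant factor, spending time exponential in $k$ on guessing the rounded lengths of the segments of a skeleton. Turko and Byrka [12] extended this to cactus graphs, where the fragments interact and their solutions are merged by dynamic programming. Neither paper considers vehicle routing.

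### 1.2 Our result

**Theorem 1.** *Deadline TSP on $n$ points with integer distances at most $\Delta$ has the following randomized algorithms, each succeeding with probability at least $1-1/n$.*

*(a) For every fixed $\varepsilon\in(0,1]$, an $O(1/\varepsilon)$-approximation whose running time is $2^{O(\log^{\varepsilon}(n\Delta))}$ times a polynomial in the input length. In particular, for every fixed $c\ge1$ there is a polynomial-time $O(c)$-approximation on instances with $\Delta\le2^{O(\log^c n)}$.*

*(b) For arbitrary $\Delta$, a polynomial-time $O(\log n/\log\log n)$-approximation.*

As far as we know, no polynomial-time $o(\log n)$-approximation was available even for shortest-path metrics of unweighted graphs.

We do not obtain a constant ratio in polynomial time for exponentially large distances. The usual scaling does not remove the assumption in (a), because rounding a distance can make a visit late. Our constants are not optimized and are far larger than that of [7].

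### 1.3 Model and preliminaries

The input consists of a set $V$ of $n\ge4$ points, a root $r\in V$, integer deadlines $D(v)\ge0$, rewards $\pi(v)\ge0$, and symmetric distances $d(u,v)\in\{0,\dots,\Delta\}$ that obey the triangle inequality. We assume $\Delta\ge1$. A walk **collects** $v$ if it visits $v$ by time $D(v)$. A solution is a walk that leaves $r$ at time 0, and $\mathrm{OPT}$ is the largest reward that a solution collects. Logarithms are binary unless written $\ln$.

We first reduce to unit rewards. Set $\pi(v)=0$ whenever $d(r,v)>D(v)$, so that the largest reward $\pi_{\max}$ is at most $\mathrm{OPT}$. We may assume that it is positive. Replace the reward of each $v$ by $\lfloor 2n\pi(v)/\pi_{\max}\rfloor$ new points with the location and deadline of $v$. These points are called **clients** and have reward 1. Rounding loses at most $\pi_{\max}/2\le\mathrm{OPT}/2$ of the original reward, and $n$ grows polynomially. From now on we count clients.

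We use the following result as a black box.

**Theorem 2 (Bansal et al. [1]).** *Given points $u,v$, a set $X\subseteq V$ and a length bound of at least $d(u,v)$, one can find in polynomial time a $u$–$v$ walk within the bound that visits at least a third as many points of $X$ as the best such walk.*

The **excess** of a $u$–$v$ walk $P$ is $\operatorname{ex}(P)=\operatorname{len}(P)-d(u,v)$. We write $P[x,y]$ for the part of $P$ from $x$ to $y$, inclusive.

**Remark 3.** We will use two elementary facts.

1. The excesses of edge-disjoint subwalks of $P$ sum to at most $\operatorname{ex}(P)$. Indeed, replacing each of them by a single hop leaves a $u$–$v$ walk.
2. The union of a finite family of intervals of a list is covered by two subfamilies, each consisting of pairwise disjoint intervals. To get them, sort a minimal covering subfamily and take every second interval.

### 1.4 Overview of techniques

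As in [8, 12], we classify the clients by the levels of a $k$-ary decomposition and keep the best level. We decompose the time axis. Within a fragment, the clients of one level form at most $k$ stages, each of which is an orienteering instance. We approximate such an instance within a constant factor, in time exponential only in a power of $k$, up to $\log\log$ factors in the exponent. This allows $k$ to be a small power of $\log n$.

**Short decompositions:** A decomposition built on all deadlines has $O(\log n/\log\log n)$ levels. Following [7], an optimal walk can also be cut into $O(\log(n\Delta))$ pieces of geometrically growing excess. A decomposition built on these pieces has a constant number of levels when $\Delta$ is quasi-polynomial.

**An unknown skeleton:** In tollbooth pricing the skeleton is determined by the input. Ours consists of points of the optimal walk, so there are $n^{\Theta(k)}$ candidates. We handle this by a dichotomy. If many disjoint sets of clients can be served between two points, repeated visits are easy to avoid. Otherwise nearly all clients of the optimal walk between these points lie in a small set that we can compute and sample from.

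**Learning from conflicts:** A dynamic program may prefer a partial solution that uses up clients needed later by the optimal walk. Then a random client of this partial solution lies on the optimal walk with noticeable probability. Two such clients reveal a piece of the future, and we repeat the selection while reserving clients for that piece. This is an approximate analogue of Monien's representative families [9].

**Fractional reservations:** The preferred partial solution can change at every stage, so we cannot afford to lose a constant factor at each change. Every piece therefore receives a fixed quota of clients, which is met exactly but fractionally. We round once, at the end.

## 2 Time decomposition

Fix an optimal solution $P^*$. After shortcutting, it consists of $r$ followed by the distinct clients that it collects. Let $t(p)$ be the time at which it visits $p$, with $t(r)=0$.

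### 2.1 Slots

A finite set of integer cut points containing 0 splits $[0,\infty)$ into left-closed, right-open intervals, called **slots**. We use two choices of cut points.

The **explicit slots** have cut points $0$, $D(v)$ and $D(v)+1$ for all clients $v$. There are at most $2n+1$ of them.

The **hidden slots** depend on $P^*$ and appear only in the analysis. Let $\varphi_0=\varphi_1=1$ and $\varphi_i=\varphi_{i-1}+\varphi_{i-2}$. Let $f_0$ be the first client of $P^*$. Let $f_{i+1}$ be the first client after $f_i$ with $\operatorname{ex}(P^*[f_i,f_{i+1}])\ge\varphi_i$, if there is one. The cut points are $0,t(f_1),t(f_2),\dots$, and the slots are numbered from 0. Let $g_i$ be the predecessor of $f_{i+1}$ on $P^*$, or the last client of $P^*$ if $f_{i+1}$ does not exist.

**Lemma 4.** *There are $O(\log(n\Delta))$ hidden slots. The clients visited during slot $i$ are exactly those of $P^*[f_i,g_i]$, and $\operatorname{ex}(P^*[f_i,g_i])\le\varphi_i-1$. For $i\ge2$ we have $\operatorname{ex}(P^*[f_{i-2},f_i])\ge\varphi_i$.*

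*Proof.* The numbers $\varphi_i$ grow exponentially, while $\operatorname{len}(P^*)\le n\Delta$. The upper bound on the excess follows from the choice of $f_{i+1}$. The hop from $g_i$ to $f_{i+1}$ increases the excess, so it has positive length and $t(g_i)<t(f_{i+1})$. This identifies the clients of slot $i$. The last claim follows from Remark 3. ∎

### 2.2 Balanced decomposition

Let $K$ be the number of slots, let $k\ge2$, and let $L=\lceil\log_kK\rceil$. For $j=0,\dots,L$, group the slots from left to right into runs of $k^{L-j}$, the last run possibly shorter. The union of a run is a **fragment of level $j$**. Thus level 0 has one fragment, and the fragments of level $L$ are the slots. For $j<L$, each fragment of level $j$ splits into at most $k$ fragments of the next level, its **children**.

Let $W_F$ be the set of clients whose deadlines lie in a fragment $F$. We also give $F$ a set of thresholds $\Theta_F$.

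- For explicit slots, $\Theta_F$ consists of the left endpoints of the children of $F$, or of the left endpoint of $F$ when $F$ has level $L$. Hence $|\Theta_F|\le k$.
- For hidden slots, $\Theta_F$ is the set of all deadlines.

### 2.3 Classification of clients

A client $p$ of $P^*$ is assigned to the last level at which $t(p)$ and $D(p)$ lie in the same fragment. Some level receives at least $\mathrm{OPT}/(L+1)$ clients.

**Definition 5.** Let $W$ be a set of clients and $\Theta$ a set of numbers. Consider a walk $s,Q_1,\dots,Q_h,s'$ started at time $t_0$, where $h\le k$ and the $Q_i$ are nonempty disjoint lists of distinct clients from $W$. The walk is **$k$-staged** for $(W,\Theta)$ if for every $i$ there is $\theta_i\in\Theta$ such that

- the last client of $Q_i$ is reached by time $\theta_i$, and
- all clients of $Q_i$ have deadlines at least $\theta_i$.

Its **size** is $\sum_i|Q_i|$.

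**Lemma 6.** *Let $F$ be a fragment of level $j$, where $j<L$ or the slots are explicit. Let $Q$ be the list of clients of level $j$ that $P^*$ visits during $F$. Suppose that $Q$ is nonempty and ends with $g$. If $s$ precedes $Q$ on $P^*$ and $t_0\le t(s)$, then the walk $s,Q,g$ started at $t_0$ is $k$-staged for $(W_F,\Theta_F)$ and ends by time $t(g)$.*

*Proof.* We have $Q\subseteq W_F$, and each $p\in Q$ is reached by time $t(p)$.

If $j<L$, group $Q$ by the child of $F$ that contains $t(p)$. The visits of a group precede the left endpoint of the next child, and its deadlines are at least that endpoint. For explicit slots this endpoint is the threshold. For hidden slots take the smallest deadline in the group.

If $j=L$ and the slots are explicit, then $F=[D(p),D(p)+1)$ and $t(p)=D(p)$ for every $p\in Q$. One stage suffices. ∎

## 3 Algorithm for a single level

Most of the paper is devoted to the following statement, in which $\gamma=1/60000$.

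**Proposition 7.** *There is a randomized algorithm that, given $s,s',t_0,W,\Theta,k$ and an integer $N\ge1$, either fails or returns an $s$–$s'$ walk that, started at $t_0$, collects at least $\gamma N$ clients of $W$. Suppose that some $k$-staged $s$–$s'$ walk for $(W,\Theta)$ of size $N$ starts at $t_0$ and ends at time $T$. Then with probability at least $1/2$ the algorithm returns a walk that ends by time $T$. The running time is $\mu^{O(k^2\log k)}$ times a polynomial in the input length, where*
$$\mu=k\cdot\min\{|\Theta|,\log(n\Delta)\}\cdot\log n .$$

### 3.1 Merging the fragments

We join the fragments by a dynamic program over ranges of deadlines, as in [1]. Sort the clients by deadline, so that each $W_F$ is a range of consecutive clients. For explicit slots, the **catalog** consists of all pairs $(W_F,\Theta_F)$ with $W_F\neq\emptyset$. For hidden slots, it consists of all nonempty ranges, each paired with the set of all deadlines. In both cases it can be computed without knowing $P^*$.

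**Lemma 8.** *Polynomially many calls to Proposition 7 on pairs from the catalog, and polynomial additional time, suffice to find a solution that collects at least $\gamma\,\mathrm{OPT}/(L+1)$ clients with probability at least $1-1/n$.*

Fragments of one level have disjoint sets $W_F$, so their gains add up. The last level of the hidden decomposition is not covered by Lemma 6. There we serve every third slot, using the time saved in the two slots before it. The proof is in Appendix A.1.

### 3.2 The skeleton

We now begin the proof of Proposition 7. Replace every client of $W$ by $60000k^2$ copies, and multiply $N$ by the same number. A staged walk remains staged when it visits all copies of each client consecutively. Collecting a $\gamma$ fraction of the new $N$ implies collecting a $\gamma$ fraction of the old one.

Until the end of Section 5, the symbols $W$, $N$ and $n$ refer to the enlarged instance. We can then write
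$$N=100k^2q,\qquad q_0=q/300,$$
where $q$ is a multiple of 600.

Fix a staged walk $s,Q_1,\dots,Q_h,s'$ of size $N$, with thresholds $\theta_i$ and end time $T$. Split each list $Q_i$ into its first and second half, and regard each half as a path.

**Definition 9.** The **segment** $A_i$ is the half of $Q_i$ with the smaller excess. Its first and last clients are $x_i$ and $y_i$, and we put $y_0=s$. The segments form the **skeleton**.

The skeleton has $50k^2q$ clients. The time saved on the other halves will pay for rounding.

### 3.3 Length rounding

Let $\mathcal E$ consist of 0 and the powers $1,2,4,\dots$ not exceeding $2n\Delta$. Every integer $e\in[0,n\Delta]$ can be rounded up to an element of $\mathcal E$ that is at most $2e$.

**Definition 10.** A **link** is a tuple $\ell=(u,v,e,\theta)$ with $u,v\in W$, $e\in\mathcal E$ and a number $\theta$. It **serves** a set $X\subseteq W$ if all deadlines in $X$ are at least $\theta$ and some $u$–$v$ walk of excess at most $e$ visits all of $X$. It **fits** the subpath $A_i[u,v]$ if $e\le2\operatorname{ex}(A_i[u,v])$ and $\theta\ge\theta_i$.

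Given $\ell$ and $Y\subseteq W$, Theorem 2 finds a subset of $Y$ served by $\ell$ whose size is at least a third of the maximum. We call this procedure the **oracle**. Every served set is stored together with its walk.

A **route** is a sequence of links. To execute it, we leave $s$ at time $t_0$. For each link in turn, we go directly to $u$ and then spend time $d(u,v)+e$ on getting to $v$. The route is **timely** if each link is finished by its own $\theta$. It **reaches $y$** at its finishing time plus the distance from its final point to $y$.

If we choose a served set for each link of a timely route, the stored walks combine into a walk that collects all these sets and is no slower than the route.

**Lemma 11 (rounding).** *There are times $\tau_0=t_0,\tau_1,\dots,\tau_h$ with $\tau_h+d(y_h,s')\le T$ and the following property. Take a timely route that reaches $y_{i-1}$ by $\tau_{i-1}$. Append any number of links that fit pairwise disjoint subpaths of $A_i$, in their order along $A_i$. Then the new route is timely and reaches $y_i$ by $\tau_i$.*

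*Proof.* Put
$$\tau_i=\tau_{i-1}+d(y_{i-1},x_i)+\operatorname{len}(A_i)+\operatorname{ex}(A_i).$$
A fitting link takes longer than its subpath by at most the excess of that subpath. By Remark 3 and the triangle inequality, the new route reaches $y_i$ by $\tau_i$.

Let $w_i$ be the last client of $Q_i$ and $T_i$ the time at which the staged walk visits it, with $w_0=s$ and $T_0=t_0$. Replacing the discarded half of $Q_i$ by one hop saves at least $\operatorname{ex}(A_i)$. Hence
$$d(w_{i-1},x_i)+\operatorname{len}(A_i)+d(y_i,w_i)+\operatorname{ex}(A_i)\le T_i-T_{i-1}.$$
By induction, $\tau_i+d(y_i,w_i)\le T_i$. So every appended link is finished by $\tau_i\le T_i\le\theta_i$, and $\tau_h+d(y_h,s')\le T$. ∎

### 3.4 Splitting the skeleton into two subproblems

Take a link $\ell$ with threshold in $\Theta$ and an integer $j\in[1,50k^2]$. Repeatedly call the oracle on the clients of $W$ not yet removed, and remove exactly $jq_0$ of the clients that it returns. The process stops in one of two ways.

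- At least $2N$ clients have been removed. Then the pair $(\ell,j)$ is **rich**.
- Before that happens, the oracle returns fewer than $jq_0$ clients. Then the pair is **poor**, and $C(\ell,j)$ denotes the set of removed clients.

For a poor pair, $|C(\ell,j)|<2N$, and every set served by $\ell$ has fewer than $3jq_0$ clients outside $C(\ell,j)$.

Fix $u,v,j$ and consider the links $(u,v,e,\theta)$ that form a poor pair with $j$. Call such a link maximal if no other one has both $e'\ge e$ and $\theta'\le\theta$. There are at most $m=\min\{|\mathcal E|,|\Theta|\}$ maximal links. Let $\operatorname{core}(u,v)$ be the union of $C(\ell,j)$ over all $j$ and all links $\ell$ that are maximal for $u,v,j$. All cores can be computed in polynomial time, and
$$|\operatorname{core}(u,v)|\le 50k^2\cdot m\cdot2N=\kappa q,\qquad\text{where }\kappa=10^4k^4m .$$
Both $\kappa$ and $\log n$ are $\mu^{O(1)}$.

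Consider a subpath $A_i[u,v]$ with $\sigma\ge q$ clients. Its **pair** consists of the number $j=\lfloor\sigma/q\rfloor$ and the link $(u,v,e,\theta_i)$, where $e$ is the excess of the subpath rounded up to $\mathcal E$. This link fits the subpath and serves its clients. We call the subpath rich or poor according to its pair.

**Lemma 12.** *If $A_i[u,v]$ is poor and has $\sigma$ clients, then at most $\sigma/100$ of them lie outside $\operatorname{core}(u,v)$.*

*Proof.* Some maximal link for $u,v,j$ has $e'\ge e$ and $\theta'\le\theta_i$. It also serves the clients of the subpath, so fewer than $3jq_0\le\sigma/100$ of them are missed. ∎

Cut each segment into **blocks** of $5q$ consecutive clients, ignoring a remainder of fewer than $5q$. The number of blocks is between $10k^2-k$ and $10k^2$. Write $B^1,\dots,B^5$ for the consecutive fifths of a block $B$.

**Definition 13.** A block $B$ is **rich** if some rich subpath of its segment contains $B^3$. Otherwise it is **poor**.

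There are at least $4k^2$ rich blocks or at least $4k^2$ poor blocks. Sections 4 and 5 give a procedure for each case. The algorithm runs both and returns the walk that ends earlier.

## 4 Rich blocks

**Lemma 14.** *There is a polynomial-time procedure that either fails or returns an $s$–$s'$ walk collecting at least $\gamma N$ clients of $W$. If at least $4k^2$ blocks are rich, it returns a walk that ends by time $T$.*

*Proof.* Consider timely routes built from rich pairs $(\ell,j)$, and let the weight of such a route be the sum of its numbers $j$. Finishing earlier never hurts timeliness. So a dynamic program finds the fastest such route for each final point and each weight up to $50k^2$. Among those of weight at least $k^2$, take the one that reaches $s'$ first. Fail if there is none.

Process its pairs in order, and let $U$ be the set of clients chosen so far. Always $|U|\le50k^2q_0\le N$. The sets removed for a rich pair $(\ell,j)$ are disjoint, have size $jq_0$, and cover at least $2N$ clients. One of them therefore has at least $jq_0/2$ clients outside $U$, and we choose it. The resulting walk collects at least $k^2q_0/2=\gamma N$ clients.

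Now suppose that at least $4k^2$ blocks are rich. Then the rich subpaths cover at least $4k^2q$ clients. By Remark 3, some pairwise disjoint rich subpaths cover at least $2k^2q$ clients. Since $\lfloor\sigma/q\rfloor\ge\sigma/(2q)$ for $\sigma\ge q$, their pairs have total weight between $k^2$ and $50k^2$. By Lemma 11 they form a timely route that reaches $s'$ by $T$. ∎

## 5 Poor blocks

Every subpath of a segment that contains the middle fifth of a poor block satisfies Lemma 12. We use this to give each poor block one fixed link, which can be guessed from any two clients of the segment that enclose the block.

### 5.1 The link of a block

Let $B$ be a poor block. A client of $B^2\cup B^4$ is **popular** if it lies in $\operatorname{core}(u,v)$ for at least nine tenths of the pairs $(u,v)\in B^1\times B^5$. By Lemma 12, each of these cores misses at most $q/20$ clients of $B^2\cup B^4$. By Markov's inequality, each of $B^2$ and $B^4$ has at least $q/2$ popular clients.

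The algorithm draws a set $R\subseteq W$ once, including each client independently with probability $\min\{1,10\ln n/q\}$. We say that $R$ is **good** if

- it contains a popular client of $B^2$ and a popular client of $B^4$ for every poor block $B$, and
- $|R\cap\operatorname{core}(u,v)|\le60\kappa\ln n$ for all $u,v\in W$.

There are at most $20k^2\le n$ requirements of the first kind, and each fails with probability at most $n^{-5}$. By the Chernoff bound, each requirement of the second kind fails with probability at most $2^{-60\kappa\ln n}$. Hence $R$ is good with probability at least $9/10$. From now on we fix a good $R$.

The set $R$ will provide the endpoints of the link. Its other two parameters come from the next lemma, which is proved in Appendix A.2.

**Lemma 15.** *For all $a,b\in W$ one can compute in polynomial time a list $\Lambda(a,b)$ of $\mu^{O(1)}$ links with the following property. If $B$ is a poor block of $A_i$, $a\in B^2$ and $b\in B^4$, then some link of $\Lambda(a,b)$ fits $A_i[a,b]$ and serves $q/4$ clients of $B^3$.*

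For every poor block $B$, fix popular clients $a_B\in R\cap B^2$ and $b_B\in R\cap B^4$. Fix also a link $\ell_B\in\Lambda(a_B,b_B)$ and a set $S_B\subseteq B^3$ of size $q/4$ served by it, as in the lemma. The algorithm does not know these objects. The links $\ell_B$ are distinct and the sets $S_B$ are disjoint.

### 5.2 Guessing a link

The procedure $\mathrm{Guess}(x,y)$ works as follows. All choices are uniform and independent, and it aborts if it must choose from an empty set.

1. Perform at most $\lceil\log_{8/7}(5k^2)\rceil$ rounds, tossing a coin before each to decide whether to continue. In a round, choose a client of $\operatorname{core}(x,y)$ and let it replace $x$ or $y$, as decided by another coin.
2. Choose $u,v\in\operatorname{core}(x,y)$.
3. Choose $a,b\in R\cap\operatorname{core}(u,v)$.
4. Return a link chosen from $\Lambda(a,b)$.

**Lemma 16.** *If $A_i[x,y]$ contains a poor block $B$, then $\mathrm{Guess}(x,y)$ returns $\ell_B$ with probability at least $\mu^{-O(\log k)}$.*

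*Proof.* Suppose that the current subpath $A_i[x,y]$ contains $B$ and has $\sigma>10q$ clients. More than $\sigma/4$ of them lie on one side of $B$, say before it. Among these, more than $\sigma/8-1$ are preceded by at least $\sigma/8$ clients of the subpath. By Lemma 12, the core contains at least $\sigma/8-1-\sigma/100\ge q$ such clients.

So with probability at least $1/(4\kappa)$ we perform another round, keep $B$ inside the subpath, and multiply $\sigma$ by at most $7/8$. Initially $\sigma\le50k^2q$. Hence with probability $\kappa^{-O(\log k)}$, step 1 ends with a subpath that contains $B$ and has at most $10q$ clients.

In that case $\operatorname{core}(x,y)$ misses at most $q/10$ clients of $B$. At most a tenth of the pairs $(u,v)\in B^1\times B^5$ have a member outside it. By popularity, at most two tenths of the pairs have a core that misses $a_B$ or $b_B$. At least $q^2/2$ pairs remain, and step 2 chooses one of them with probability at least $1/(2\kappa^2)$.

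Step 3 then chooses $(a_B,b_B)$ with probability at least $(60\kappa\ln n)^{-2}$. Step 4 chooses $\ell_B$ with probability $\mu^{-O(1)}$. ∎

### 5.3 Plans

Put $H=8\lceil\log n\rceil$. To **supply** a link means to list $H$ sets served by it, each of size exactly $q_0$, with repetitions allowed. Given some supplied links, the **load** $z(x)$ of a client $x$ is the number of listed sets that contain it, divided by $H$. We write $z(X)=\sum_{x\in X}z(x)$.

**Definition 17.** A **plan** consists of a timely route and a set of **reserved** links, all of them supplied, such that every load is at most 1. A poor block $B$ is **crowded** if $z(S_B)>q/8$.

Reserved links contribute to the loads but are not executed. The next lemma shows that blocks that are not crowded can all receive their full quota at once. Its proof, in Appendix A.3, uses an exponential potential in the manner of [10].

**Lemma 18.** *There is a polynomial-time procedure that takes supplied links with loads at most 1 and a list of further links. It either fails or supplies the further links so that all loads stay at most 1. It does not fail if the further links are the links $\ell_B$ of distinct poor blocks, none of which is crowded.*

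A plan is turned into a walk by the greedy argument for maximum coverage, as in [4].

**Lemma 19.** *Given a plan whose route has $c$ links, one can choose a listed set for each of these links so that the union has at least $cq_0/2$ clients.*

*Proof.* For each link in turn, choose the listed set that adds the most new clients. Let $U$ be the final union, and let $z_\ell$ be the load caused by $\ell$. The link $\ell$ adds at least the average of $|X\setminus U|$ over its listed sets $X$, which equals $q_0-z_\ell(U)$. Summing over the route gives $|U|\ge cq_0-z(U)\ge cq_0-|U|$. ∎

### 5.4 Constructing a global route

We compute families of plans $\mathcal P_0,\dots,\mathcal P_k$, where $\mathcal P_0$ contains only the empty plan.

Let $I$ be a sequence of links and $J$ a set of links, with no link occurring twice in $I$ and $J$ together. To **adapt** a plan to $(I,J)$, we append $I$ to its route and make $J$ its set of reserved links. The sets are handled as follows.

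- Links of the old route keep their sets.
- Links of $I$ and $J$ that were reserved in the old plan keep their sets.
- All other old reservations are discarded.
- The remaining links of $I$ and $J$ are then supplied by Lemma 18.

The adaptation fails if that procedure fails or the new route is not timely.

To build $\mathcal P_i$, we run the following **trial** $M$ times for every $x,y\in W$ and every $c\in\{0,\dots,10k^2\}$. The number $M=\mu^{O(k^2\log k)}$ is fixed in the proof below.

1. Choose a number uniformly from $\{0,\dots,10k^2\}$, and let $I$ consist of that many independent outputs of $\mathrm{Guess}(x,y)$. Set $J=\emptyset$.
2. Adapt every plan of $\mathcal P_{i-1}$ to $(I,J)$. Among the resulting plans whose route has exactly $c$ links, let $\Pi$ be one that reaches $y$ first.
3. If $|J|=10k^2$, or otherwise with probability $1/2$, add $\Pi$ to $\mathcal P_i$ and stop.
4. Draw clients $x',y'$ independently, with probabilities proportional to their loads in $\Pi$. Add $\mathrm{Guess}(x',y')$ to $J$ and return to step 2.

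A trial is abandoned if one of its steps cannot be carried out or if it guesses the same link twice.

**Lemma 20.** *With probability at least $9/10$, the following holds for all $i=0,\dots,h$. There are a set $\mathcal A_i$ containing all but at most $2ki$ of the poor blocks and a plan $\Pi_i\in\mathcal P_i$ such that:*

1. *the route of $\Pi_i$ reaches $y_i$ by time $\tau_i$;*
2. *its number of links equals the number of blocks of $\mathcal A_i$ in the segments $A_1,\dots,A_i$;*
3. *for every $B\in\mathcal A_i$ in a later segment, $\ell_B$ is reserved in $\Pi_i$ or $B$ is not crowded in $\Pi_i$.*

*Proof.* For $i=0$ take all poor blocks and the empty plan. Suppose that the claim holds for $i-1$, and condition on $\mathcal P_{i-1}$. Call a block of $\mathcal A_{i-1}$ a *future block* if it lies in a segment after $A_i$. Let $c$ be the number of blocks of $\mathcal A_{i-1}$ in $A_1,\dots,A_i$, and consider a trial for $(x_i,y_i,c)$.

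Call the trial *faithful* as long as $I$ lists, in order, the links of the blocks of $\mathcal A_{i-1}$ in $A_i$, and $J$ contains only links of future blocks. By Lemma 16, it is faithful after step 1 with probability at least $\mu^{-O(k^2\log k)}$.

**Selecting a plan:** In a faithful trial the adaptation of $\Pi_{i-1}$ succeeds. Indeed, by property 3 every link that needs new sets belongs to a block that is not crowded, and discarding reservations only lowers the loads. So Lemma 18 applies. By Lemma 11, the new route is timely and reaches $y_i$ by $\tau_i$. It has $c$ links.

Step 2 may prefer an entirely different plan. Whichever plan $\Pi$ it selects, that plan also has $c$ links on its route and reaches $y_i$ by $\tau_i$. Call a future block $B$ *endangered* if it is crowded in $\Pi$ and $\ell_B\notin J$.

**Few endangered blocks:** Suppose that no segment has more than two endangered blocks. With probability at least $1/2$, step 3 stores $\Pi$. Then $\Pi_i=\Pi$ satisfies all three properties, with $\mathcal A_i$ obtained from $\mathcal A_{i-1}$ by deleting the at most $2k$ endangered blocks.

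**Many endangered blocks:** Otherwise some segment contains endangered blocks $B',B,B''$ in this order. Then $|J|<10k^2$, so step 4 is executed with probability $1/2$. The plan $\Pi$ has at most $20k^2$ links, so its total load is at most $20k^2q_0$. Each of the events $x'\in S_{B'}$ and $y'\in S_{B''}$ therefore has probability at least
$$\frac{q/8}{20k^2q_0}\ge\frac1{k^2}.$$
When both occur, the subpath from $x'$ to $y'$ contains $B$. By Lemma 16, the trial thus adds $\ell_B$ to $J$ and stays faithful with probability at least $\mu^{-O(\log k)}$.

A faithful trial can enlarge $J$ at most $10k^2$ times. Hence a single trial stores a suitable plan with probability at least some $p=\mu^{-O(k^2\log k)}$. With $M=\lceil\ln(10k)/p\rceil$, all $M$ trials miss with probability at most $1/(10k)$. A union bound over $i\le h\le k$ completes the proof. ∎

### 5.5 Summing up

Among all stored plans whose route has at least $2k^2$ links, the procedure takes the one that reaches $s'$ first. It fails if there is none. By Lemma 19, the resulting walk collects at least $k^2q_0\ge\gamma N$ clients.

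Suppose that at least $4k^2$ blocks are poor. With probability at least $(9/10)^2>1/2$, the set $R$ is good and the conclusion of Lemma 20 holds. The route of $\Pi_h$ then has at least $4k^2-2kh\ge2k^2$ links. It reaches $s'$ by time $\tau_h+d(y_h,s')\le T$.

Each family contains at most $n^2(10k^2+1)M$ plans. Each trial adapts the plans of the previous family at most $10k^2+1$ times. The running time is therefore $M^2$ times a polynomial. Together with Lemma 14, this proves Proposition 7.

## 6 Concluding remarks

Theorem 1 follows from Lemma 8 and Proposition 7 once we choose the slots and the arity.

For part (a), put $\beta=\log(n\Delta)$. Use hidden slots and $k=\max\{2,\lceil\beta^{\varepsilon/3}\rceil\}$. There are $O(\beta)$ slots, so $L=O(1/\varepsilon)$. Moreover $\mu=\beta^{O(1)}$, and for fixed $\varepsilon$
$$\mu^{O(k^2\log k)}=2^{O(\beta^{2\varepsilon/3}\log^2\beta)}=2^{O(\beta^\varepsilon)}.$$
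If $\Delta\le2^{O(\log^cn)}$ and $\varepsilon=1/c$, this is polynomial in $n$.

For part (b), use explicit slots and $k=\lceil\log^{1/3}n\rceil$. Then $L=O(\log n/\log\log n)$. Every set of thresholds in the catalog has at most $k$ elements, so $\mu\le k^2\log n$ regardless of $\Delta$. Hence $\mu^{O(k^2\log k)}=n^{o(1)}$. This completes the proof of Theorem 1. ∎

We leave open whether a constant ratio can be achieved in polynomial time for exponentially large distances, and whether the sampling in Section 5 can be derandomized.

## A Deferred proofs

### A.1 Merging the fragments

**Lemma 8.** *Polynomially many calls to Proposition 7 on pairs from the catalog, and polynomial additional time, suffice to find a solution that collects at least $\gamma\,\mathrm{OPT}/(L+1)$ clients with probability at least $1-1/n$.*

*Proof.* The table entry $(b,v,c)$ holds the shortest $r$–$v$ walk found so far that collects at least $c$ of the first $b$ clients in deadline order. Initially, the entry $(0,r,0)$ holds the trivial walk.

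Process the entries in increasing order of their first index. Consider an entry $(a,s,c)$ whose walk ends at time $t_0$. For every point $v$ and every catalog pair $(W,\Theta)$ whose range lies after position $a$, generate the following $s$–$v$ walks.

- For each $N\le n$, call Proposition 7 with $s'=v$ independently $\lceil2\log n\rceil$ times.
- For each point $f$ and each value $e=\varphi_i-1\le 2n\Delta$, go directly to $f$, arriving at time $t'=t_0+d(s,f)$. Continue to $v$ by Theorem 2, with length bound $d(f,v)+e$ and target set
$$X=\{x\in W: t'+d(f,x)+e\le D(x)\}.$$

A walk of the second kind collects every client of $X$ that it visits. Indeed, by Remark 3 each prefix of its part after $f$ has excess at most $e$.

Suppose that a generated walk collects $c'$ clients of $W$, and that $W$ ends at position $b$. Append it to the stored walk and offer the result to all entries $(b,v,c'')$ with $c''\le c+c'$. Finally, return the stored walk that collects the most clients.

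For the analysis, fix a level $j$ with at least $\mathrm{OPT}/(L+1)$ clients.

**Levels covered by Lemma 6:** List in time order the fragments of level $j$ during which $P^*$ visits a client of that level. Suppose that the $i$-th has $N_i$ such clients, the last being $p_i$, and that its range ends at position $b_i$. We claim that the entry
$$\Big(b_i,\;p_i,\;\sum_{i'\le i}\lceil\gamma N_{i'}\rceil\Big)$$
holds a walk that ends by time $t(p_i)$. Given the previous entry, Lemma 6 provides a staged walk of size $N_i$ that ends by $t(p_i)$. So the inductive step fails with probability at most $n^{-2}$. There are at most $n$ steps, and the last entry gives the required solution.

**The last level for hidden slots:** Choose a residue modulo 3 whose slots contain at least a third of the clients of level $L$. Use those slots with this residue that contain such clients. We show by induction that, for each used slot $i$, the table holds a walk that reaches $g_i$ by time $t(g_i)$ and counts at least a third of the level-$L$ clients of the used slots so far. The first index of its entry is the end of the range of slot $i$.

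Let $s$ be the last client of the previous used slot, or $r$ if there is none. The stored walk reaches $s$ by $t(s)$. Consider the walk of the second kind for the range of slot $i$, with $f=f_i$, $v=g_i$ and $e=\varphi_i-1$.

If $i\ge2$, then $P^*[s,f_i]$ contains $P^*[f_{i-2},f_i]$, so Lemma 4 gives $t'\le t(f_i)-e$. The same inequality holds for $i\le1$, where $e=0$. Every level-$L$ client $x$ of slot $i$ therefore belongs to $X$, since
$$t'+d(f_i,x)+e\le t(f_i)+d(f_i,x)\le t(x)\le D(x).$$
The walk $P^*[f_i,g_i]$ visits all these clients and has excess at most $e$. So Theorem 2 collects at least a third as many clients of $X$. The new walk ends by $t'+d(f_i,g_i)+e\le t(g_i)$.

In total we collect at least a ninth as many clients as level $L$ has, and $1/9\ge\gamma$. ∎

### A.2 The link of a block

**Lemma 15.** *For all $a,b\in W$ one can compute in polynomial time a list $\Lambda(a,b)$ of $\mu^{O(1)}$ links with the following property. If $B$ is a poor block of $A_i$, $a\in B^2$ and $b\in B^4$, then some link of $\Lambda(a,b)$ fits $A_i[a,b]$ and serves $q/4$ clients of $B^3$.*

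*Proof.* Let $C=\operatorname{core}(a,b)$. From $C$ we compute a list of thresholds and a list of excess values, and $\Lambda(a,b)$ consists of all their combinations. For $B,a,b$ as in the statement, Lemma 12 gives $|B^3\cap C|\ge0.97q$.

**Thresholds:** Sort $C$ by deadline and list the deadlines at positions divisible by $q/4$. There are at most $4\kappa$ of them. The clients of $C$ with deadlines at least $\theta_i$ form a suffix that contains $B^3\cap C$. Let $\theta$ be the deadline at the first listed position of this suffix. Then $\theta\ge\theta_i$, and fewer than $q/4$ clients of the suffix precede that position. So we can fix a set $S\subseteq B^3\cap C$ of exactly $q/2$ clients with deadlines at least $\theta$.

**Excess values:** We cannot list all of $\mathcal E$, because $|\mathcal E|$ may be much larger than $\mu$. We use an argument resembling the analysis of sortedness testers [5]. Define
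$$\rho(x,y)=d(a,x)+d(x,y)-d(a,y).$$
This function is nonnegative and obeys the triangle inequality. The excess of a walk that starts at $a$ is the sum of $\rho$ over its hops.

Now sort $C$ by distance from $a$. For $x$ before $y$ in this order, give the pair $\{x,y\}$ the *cost* $\max\{\rho(x,y),\rho(y,b)\}$. Give it a *weight* equal to the reciprocal of the difference between the positions of $x$ and $y$. The total weight is at most $\kappa q(1+\ln n)$. Put
$$\delta=\frac1{16\kappa},\qquad\omega=\frac{\delta q}{32}.$$

Scan the pairs in order of cost, and mark a pair whenever the accumulated weight reaches or passes a new positive multiple of $\omega$. Let $Z$ consist of 0 and the costs of the marked pairs, so that $|Z|=O(\kappa^2\log n)$. We list all $e\in\mathcal E$ with $\lambda\le e\le4n\lambda$ for some $\lambda\in Z$. This gives $O(\kappa^2\log^2n)$ values.

**Pairs of large cost:** Let $e^*=\operatorname{ex}(A_i[a,b])$. Every pair in $S$ has cost at most $e^*$. To see this, let $x$ precede $y$ in the order of $C$. We have $\rho(y,b)\le e^*$, since $y$ lies on $A_i[a,b]$. One of $\rho(x,y)$ and $\rho(y,x)$ is at most $e^*$, according to the order of $x$ and $y$ on that path. Finally, $\rho(x,y)\le\rho(y,x)$ because $d(a,x)\le d(a,y)$.

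Let $\lambda$ be the largest element of $Z$ not exceeding $e^*$. Call a pair in $S$ *bad* if its cost exceeds $\lambda$. The pairs with costs in $(\lambda,e^*]$ are consecutive in the scan, and none is marked. Hence the bad pairs have total weight less than $\omega$.

Call $x\in S$ *regular* if both of the following hold.

- The bad pairs containing $x$ have total weight less than $\delta/2$.
- In every interval of $C$ that contains $x$, at least a $\delta$ fraction of the clients belong to $S$.

At most $2\omega/(\delta/2)=q/8$ clients violate the first condition. By Remark 3, the intervals that are too sparse together contain at most $2\delta|C|\le q/8$ clients of $S$. So at least $q/4$ clients are regular.

**A cheap walk:** Let $x$ and $y$ be regular, with $x$ before $y$, and suppose that the interval from $x$ to $y$ has $w$ clients. At least $\delta w$ of them belong to $S$. Fewer than $\delta w/2$ form a bad pair with $x$, and the same holds for $y$. So some client $p\in S$ of the interval, possibly $x$ or $y$ itself, forms a bad pair with neither. It follows that
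$$\rho(x,y)\le\rho(x,p)+\rho(p,y)\le2\lambda .$$
Also, $y$ is the later member of a pair that is not bad, namely $\{p,y\}$, or $\{x,y\}$ when $p=y$. Hence $\rho(y,b)\le\lambda$.

Consider the walk from $a$ through all regular clients, in the order of $C$, to $b$. Its first hop has $\rho=0$, so its excess is at most $2n\lambda$. The path $A_i[a,b]$ visits the same clients with excess $e^*$. Thus excess $e'=\min\{e^*,2n\lambda\}$ suffices to visit them, and $\lambda\le e'\le2n\lambda$.

Round $e'$ up to $e\in\mathcal E$. Then $\lambda\le e\le4n\lambda$, so $e$ is listed, and $e\le2e^*$. The link $(a,b,e,\theta)$ fits $A_i[a,b]$ and serves the regular clients. ∎

### A.3 Plans

**Lemma 18.** *There is a polynomial-time procedure that takes supplied links with loads at most 1 and a list of further links. It either fails or supplies the further links so that all loads stay at most 1. It does not fail if the further links are the links $\ell_B$ of distinct poor blocks, none of which is crowded.*

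*Proof.* Let $W'$ be the set of clients whose initial load is at most $3/4$. Give each $x\in W'$ a counter $\nu(x)$, initially 0.

Perform $H$ rounds. In each round, process the further links one at a time. For a link $\ell$, find the smallest integer $b$ for which the oracle, applied to $\{x\in W':\nu(x)\le b\}$, returns at least $q_0$ clients. Only values up to the largest counter need to be tried. List $q_0$ of the returned clients as a set for $\ell$, and increase their counters by 1.

Fail if no such $b$ exists or if some final counter exceeds $H/4$. If the procedure does not fail, all loads are at most 1.

Now suppose that the further links are as in the last sentence of the lemma. For each of their blocks $B$ we have $z(S_B)\le q/8$, so at most $q/6$ clients of $S_B$ lie outside $W'$. Fix a set $S'_B\subseteq S_B\cap W'$ of size $q/12$. Define
$$\Phi=\sum_{x\in W'}2^{\nu(x)},\qquad\Phi_B=\sum_{x\in S'_B}2^{\nu(x)}.$$

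When $\ell_B$ is processed, let $b^*$ be the $(q/24)$-th smallest counter in $S'_B$. At least $q/24$ counters in $S'_B$ are at least $b^*$, so $2^{b^*}\le24\Phi_B/q$. At least $q/24$ of them are at most $b^*$, so for $b=b^*$ the oracle returns at least $q/72\ge q_0$ clients. Hence the procedure finds some $b\le b^*$, and $\Phi$ grows by at most
$$q_0\cdot\frac{24\,\Phi_B}{q}=0.08\,\Phi_B .$$

The sets $S'_B$ are disjoint, and counters never decrease. So the growth of $\Phi$ during a round is at most $0.08$ times its value at the end of the round. A round therefore multiplies $\Phi$ by at most $1/0.92<2^{1/8}$.

Initially $\Phi\le n$, so finally $\Phi\le n2^{H/8}$. Every counter is then at most $\log n+H/8\le H/4$, and the procedure does not fail. ∎
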